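\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{subsection}
\newtheorem{dfn}{Definition}[subsection]
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\newcommand\Q{\mathbb{Q}}
\newcommand\hh{\mathfrak{h}}
\newcommand\mm{\mathfrak{m}}
\newcommand\nn{\mathfrak{n}}
\newcommand\ft{\mathfrak{t}}
\newcommand\bb{\mathfrak{b}}
\newcommand\GG{\mathfrak{G}}
\newcommand\grt{\mathfrak{grt}}
\newcommand\GC{\mathrm{GC}}
\newcommand\cF{\mathcal{F}}
\newcommand\cR{\mathcal{R}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Sp{\mathrm{Sp}}

\begin{document}
\title{The normalizer of the Johnson image}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

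\begin{abstract}
We determine, in a stable range, the normalizer of the image of the Johnson
homomorphisms in the Lie algebra of symplectic derivations. Its quotient by the
Johnson image is the Grothendieck--Teichm\"uller Lie algebra. In the same range,
and from weight three on, this Lie algebra also gives all the outer derivations
of the Torelli Lie algebra. For the proof we reduce the complex controlling these
derivations to Kontsevich's graph complex. As an application, we show that the
Galois obstructions fill the normalizer exactly in those weights where the
Deligne--Drinfeld conjecture holds.
\end{abstract}

\section{Introduction}
Let $\Sigma$ be a compact connected oriented surface of genus $g$ whose boundary
is a circle. We write $\mathcal{M}_{g,1}$ for its mapping class group,
$\mathcal{I}_{g,1}$ for its Torelli group, and $H=H_1(\Sigma;\Q)$. Let
$\hh=\bigoplus_{k\ge1}\hh(k)$ be the Lie algebra of positive derivations of the
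free Lie algebra on $H$ that annihilate the symplectic form. Here $\hh(k)$
raises word length by $k$, and we call $k$ the weight. The Johnson
homomorphisms, in the form given to them by Morita \cite{Mo93}, embed the graded
quotients of the Johnson filtration into $\hh$. Their images span a Lie
subalgebra $\mm\subset\hh$, {\it the Johnson image}.

Kawazumi and Kuno \cite{KK} found the logarithm $-L^{\theta}(C)$ of the Dehn
twist along a simple closed curve $C$, as a symplectic derivation. These
logarithms generate the Lie algebra of the Zariski closure of
$\mathcal{M}_{g,1}$ acting on the completed fundamental group. By Hain
\cite{Ha97}, the associated graded of that Lie algebra is
$\mathfrak{sp}(H)\ltimes\mm$. To locate it among all symplectic derivations has
been a guiding problem of the subject. After the traces of Morita \cite{Mo93}
and Enomoto--Satoh \cite{ES}, the size of $\mm(k)$ for large $g$ was determined
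through the work of Kupers--Randal-Williams \cite{KRW2},
Felder--Naef--Willwacher \cite{FNW} and Naef--Willwacher \cite{NW}.

One part of the cokernel $\hh/\mm$ has a different origin. The absolute Galois
group acts on the completed fundamental group and normalizes the action of
$\mathcal{M}_{g,1}$. Using theorems of Takao \cite{Ta} and Brown \cite{Br}, Hain
\cite{Ha20} showed that the resulting {\it arithmetic Johnson image}
$\hat{\mm}\subset\hh$ contains $\mm$ as an ideal, and that $\hat{\mm}/\mm$ is a
free Lie algebra with one generator in each of the weights $6,10,14,\dots$.
Morita \cite{Mo99} asked for a topological description of these {\it Galois
obstructions}. Morita, Sakasai and Suzuki \cite{MSS15} \cite{MSS26} studied the
first of them, in weight six.

The Galois obstructions are symmetries of $\mm$, so one would like to know all
such symmetries. In genus zero the corresponding question, with conditions
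imposed on the inertia generators, leads to Ihara's stable derivation algebra
\cite{Ih} and to Drinfeld's Grothendieck--Teichm\"uller Lie algebra $\grt_1$
\cite{Dr}. In this paper we answer it in large genus. No inertia condition is
imposed, and only one surface is used.

\subsection{Statement of the main results}
Let
$$\nn:=\{x\in\hh;\ [x,\mm]\subset\mm\}$$
be the normalizer of the Johnson image. We double the usual weights of $\grt_1$.
Thus $\grt(k)$ denotes its part of weight $k/2$ when $k$ is even, and
$\grt(k)=0$ when $k$ is odd.

\begin{thm}[$=$Theorem \ref{thm:normalizer}]
\label{thm:intro1}
For $k\ge1$ and $g\ge 3k+9$ there is an isomorphism
$$\grt(k)\overset{\cong}{\longrightarrow}\nn(k)/\mm(k).$$
These isomorphisms preserve the Lie bracket as long as the total weight stays in
this range. The group $\Sp(H)$ acts trivially on $\nn(k)/\mm(k)$.
\end{thm}

The second theorem makes no reference to the action on the fundamental group.
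Let $\ft$ be {\it the Torelli Lie algebra}, that is, the rational graded Lie
algebra of the lower central series of $\mathcal{I}_{g,1}$.

\begin{thm}[$=$Theorem \ref{thm:derivations}]
\label{thm:intro2}
Let $k\ge3$ and $g\ge3k+9$. The derivations of weight $k$ of $\ft$, and those of
$\mm$, are exactly the ones induced by elements of $\nn(k)$. In both cases the
space of outer derivations of weight $k$ is isomorphic to $\grt(k)$.
\end{thm}

So $\grt_1$ can be recovered from the lower central series of the Torelli groups
alone. The derivations are not assumed to commute with $\Sp(H)$, or to respect
Dehn twists or subsurfaces.

The Deligne--Drinfeld conjecture states that $\grt_1$ is free on generators of
weights $3,5,7,\dots$. We neither prove it nor use it in the two theorems.

\begin{cor}[$=$Corollary \ref{cor:galois}]
Let $k\ge1$ and $g\ge3k+9$. If $k$ is odd, then $\nn(k)=\hat{\mm}(k)=\mm(k)$. If
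$k$ is even, then $\nn(k)=\hat{\mm}(k)$ if and only if the Deligne--Drinfeld
conjecture holds in weight $k/2$.
\end{cor}

All three statements are stable. We make no claim for weights that are large
compared with the genus.

\subsection{Graph complexes and derivations}
We rely on two earlier theorems. By \cite{FNW} and \cite{NW}, the Johnson image
is stably the cohomology of a Lie algebra $\GG$ of graphs with hairs labelled by
$H$. By Willwacher \cite{Wi}, $\grt_1$ is the zeroth cohomology of Kontsevich's
graph complex $\GC$. Our work is to compute the derivations of the first object
in terms of the second.

Invariant theory turns a derivation of $\GG$ into a series of graphs whose hairs
are partitioned into blocks. This description by partitions is due to
Kupers--Randal-Williams \cite{KRW1}, and it rests on the contraction formula of
Kawazumi--Morita \cite{KM}. The main point is that a block contributes almost
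nothing as soon as a second block is present. A block that is alone contributes
$\GC$; this case is essentially a theorem of Turchin--Willwacher \cite{TW}. What
is left over comes from the boundary of $\Sigma$. It is a complex of rooted
graphs, whose acyclicity goes back to Kontsevich (see \cite{SW}).

The idea of letting $\GC$ act on decorated graphs by insertion is taken from
\cite{Wi} and Campos--Willwacher \cite{CW}. Apart from the results quoted in
\S2.2 and \S6.4, we prove what we need, since we require these ingredients in a
particular form.

\subsection{Organization of the paper}
Section 2 recalls $\GG$ and states the results we quote. In section 3 we enlarge
$\GC$ to a Lie algebra $\bb$ that acts on the Chevalley--Eilenberg complex of
$\GG$. Section 4 introduces block graphs, and section 5 computes their
cohomology in terms of $\bb$. The main results are proved in section 6.

\subsection{Conventions}
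\begin{enumerate}
\item We work over $\Q$, and write $\Sp=\Sp(H)$. The weight $k$ part of an
object $X$ is $X(k)$. The word degree means cohomological degree.
\item The vertices of a graph have degree $2$. Its edges are undirected and have
degree $-1$. So the edges are ordered up to sign, and a graph with a double edge
is zero. Newly created edges are always placed first.
\item A tadpole is an edge whose two ends lie at the same vertex. Tadpoles are
allowed. A hair is a half-edge with a free end, and it counts towards the
valence of its vertex.
\item The numbers of vertices, edges and hairs are $V$, $E$ and $N$. The loop
order of a connected graph is $\ell=E-V+1$.
\item All filtrations are finite in each degree, or descending and complete. We
may therefore test acyclicity on the associated graded. We also use freely that
coinvariants of finite groups and invariants of $\Sp$ are exact.
\end{enumerate}

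\section{The Johnson image and graphs with hairs}

\subsection{The Lie algebra $\GG$}
Let $W$ be the space $H$ placed in degree $-1$. The intersection form is a
graded symmetric pairing on $W$. Consider graphs, not necessarily connected,
whose hairs are labelled multilinearly by $W$. Such a graph has degree
$|\Gamma|=2V-E-N$ and weight $2(E-V)+N$. Let $\cF^{\rm all}$ be the space they
span, completed by the number of vertices. It is a graded commutative algebra
under disjoint union.

The operator $\Delta$ sums over the unordered pairs of hairs. It joins the two
hairs into an edge and pairs their labels. Set
$$\{X,Y\}:=\Delta(XY)-\Delta(X)Y-(-1)^{|X|}X\Delta(Y).$$

Let $\cF\subset\cF^{\rm all}$ be spanned by the graphs whose vertices all have
valence at least $3$. On $\cF$, let $\delta$ be the sum over all ways of
splitting a vertex into two vertices of valence at least $3$ joined by a new
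edge. Put $d:=\delta+\Delta$.

The non-empty connected graphs in $\cF$, with degree $|\Gamma|+1$, form a dg Lie
algebra $\GG$ with differential $d$ and bracket $\{\ ,\ \}$. It is finite
dimensional in each weight, and trivalent trees have degree $0$. The complex
$\cF$ is its Chevalley--Eilenberg chain complex. In particular $\cF$ is a
coalgebra with space of primitives $\GG$. Up to rescaling graphs by scalars,
$\GG$ is the version with tadpoles of the complex $\mathsf{GC}_{(g),1}$ of
\cite{FNW} and \cite{NW}.

In weight one there are only the tripods, which span $\Lambda^3H=\hh(1)$, and
the tadpoles with one hair. Hence
$$H^0(\GG)(1)=U:={\rm Ker}(\Lambda^3H\to H),$$
where the map is the contraction.

\subsection{Known results}
\begin{thm}[\cite{FNW}; \cite{NW}, \S\S2.1, 2.2, 3.1]
\label{thm:FNW}
\begin{enumerate}
\item[{\rm (1)}] For every $g$, the complex $(\GG,\delta)$ has no cohomology in
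negative degrees. The cohomology of its tree part is the Lie algebra $\hh$,
placed in degree $0$.
\item[{\rm (2)}] If $2\le k\le g/3$, then $H^i(\GG)(k)=0$ for $i\ne0$, and
taking the tree part is an isomorphism $H^0(\GG)(k)\cong\mm(k)$.
\item[{\rm (3)}] If $g\ge6$, then $\mm(1)=\hh(1)$ and $\mm(2)=\hh(2)=[U,U]$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Ha97}; \cite{NW}, Theorem 1]
\label{thm:Hain}
Let $g\ge6$. The Lie algebra $\ft$ is generated by $\ft(1)=\mm(1)$, with
quadratic relations, and it surjects onto $\mm$. In weight two the kernel is a
central line. In weights $3\le k\le g/3$ the kernel is zero.
\end{thm}

Let $\GC$ be spanned by the connected graphs without hairs whose valences are at
least $3$. We give such a graph the degree $2V-E-2$ and the weight $2\ell$. The
differential is $\delta$, and the bracket is the commutator of insertion
(see \S3.1).

\begin{thm}[\cite{Wi}, Theorem 1.1 and Proposition 3.4]
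\label{thm:Wi}
We have $H^i(\GC)=0$ for $i<0$. There is an isomorphism of graded Lie algebras
$H^0(\GC)\cong\bigoplus_k\grt(k)$.
\end{thm}

\section{An action of Kontsevich's graph complex}

\subsection{Insertion and attachment}
In this subsection valences are arbitrary. Let $\gamma$ be a graph without
hairs. For $F\in\cF^{\rm all}$, let $R_\gamma F$ be the sum over all ways of
replacing a vertex of $F$ by $\gamma$ and reattaching its half-edges, hairs
included, to vertices of $\gamma$.

A {\it rooted graph} is a graph without hairs that has a distinguished vertex,
the root. The other vertices are called inner, and only they are counted in $V$.
For a rooted graph $\phi$, let $I_\phi F$ be the sum over all ways of deleting
the root and attaching its half-edges to vertices of $F$. We give $\phi$ the
degree $2V-E$ and the weight $2(E-V)$, which are those of $I_\phi$.

Define $R_\gamma\phi$ by inserting at inner vertices only. Define $\phi*\phi'$
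by attaching the half-edges at the root of $\phi$ to all vertices of $\phi'$,
including its root. Directly from the definitions,
\begin{equation}
\label{eq:brackets}
\begin{gathered}
{[R_\gamma,R_{\gamma'}]}=R_{[\gamma,\gamma']},\quad\text{where }
[\gamma,\gamma']:=R_\gamma\gamma'-(-1)^{|\gamma||\gamma'|}R_{\gamma'}\gamma,\\
[R_\gamma,I_\phi]=I_{R_\gamma\phi},\qquad I_\phi I_{\phi'}=I_{\phi*\phi'},\qquad
[\Delta,R_\gamma]=[\Delta,I_\phi]=0.
\end{gathered}
\end{equation}
So unrooted and rooted graphs together span a graded Lie algebra. It acts on
$\cF^{\rm all}$ and commutes with $\Delta$.

We need three of its elements. Let $m$ be one half of the graph with two
vertices and one edge. Let $\lambda$ be the rooted graph with one inner vertex
joined to the root by one edge. Let $\vartheta$ consist of an isolated root and
one inner vertex with a tadpole. Then $R_m$ sums over all splittings of a
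vertex, $I_\lambda$ attaches a univalent vertex, and $I_\vartheta$ multiplies by
a vertex with a tadpole. Put
$$M:=m-\lambda-g\,\vartheta.$$

Let $\kappa_2\in W^{\otimes2}$ be minus the inverse of the pairing. Its full
contraction is $2g$, since $W$ is odd. Let $z_0$ be one half of a single vertex
with two hairs labelled by $\kappa_2$.

\begin{lem}
\label{lem:conj}
We have $[M,M]=0$. For $F\in\cF$,
$$(M+\Delta)(e^{z_0}F)=e^{z_0}\,dF.$$
\end{lem}

\begin{proof}
Graphs with an odd symmetry vanish, and one checks that
$$R_mm=0,\qquad R_m\lambda=\lambda*\lambda,\qquad
R_m\vartheta=\lambda*\vartheta+\vartheta*\lambda,\qquad\vartheta*\vartheta=0.$$
These identities give $[M,M]=0$.

Next we sort the terms of $R_mF$. Those with a univalent vertex add up to
$I_\lambda F$. Those with a bivalent vertex on an edge cancel in pairs, since
subdividing from the two ends gives opposite orderings. Let $BF$ be the sum of
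the terms with a bivalent vertex on a hair. Then $(R_m-I_\lambda)F=\delta F+BF$.
By the choice of $\kappa_2$ we have $\{z_0,F\}=-BF$. In the same way,
$$(R_m-I_\lambda)z_0+\tfrac12\{z_0,z_0\}=0,\qquad \Delta z_0=g\,I_\vartheta1.$$
The formula follows, because $R_m-I_\lambda$ is a derivation and $\Delta$ has
order two.
\end{proof}

\subsection{The Lie algebra $\bb$}
Let $\cR$ be spanned by the rooted graphs with the following properties. The
inner vertices have valence at least $3$, they span a non-empty connected
subgraph, and the root has no tadpole. The root may be isolated. Put
$$\bb:=\GC\oplus\cR.$$
In the commutator of two elements of $\cR$, the terms with disconnected inner
part cancel. So $\bb$ is a Lie algebra, and $\cR$ is an ideal.

The cancellations of univalent and bivalent vertices in Lemma \ref{lem:conj}
show that $[M,\ ]$ preserves $\bb$. We take it as the differential. Explicitly:
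\begin{itemize}
\item For $\gamma\in\GC$ we have
$[M,\gamma]=\delta\gamma+\gamma_1\pm gR_\gamma\vartheta$. Here $\gamma_1$ is the
sum of all ways of joining $\gamma$ to a root by one edge.
\item For $\phi\in\cR$, the element $[M,\phi]$ has three kinds of terms. The
first is $\delta\phi$. In the second, at least two edges are moved from the root
to a new inner vertex, which is joined to the root. In the third, at least one
edge is moved from the root to a new inner vertex with a tadpole, and the
coefficient is $\pm g$.
\end{itemize}
The projection $\bb\to\GC$ is a map of dg Lie algebras.

\begin{lem}
\label{lem:action}
For $a\in\bb$, the operator $\hat a:=e^{-z_0}a\,e^{z_0}$ preserves $\cF$ and is
a coderivation of $\cF$. The map $a\mapsto\hat a$ is a Lie homomorphism, and
$[d,\hat a]=\widehat{[M,a]}$. If $X$ is connected, every connected term of
$\hat aX$ has positive loop order.
\end{lem}

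\begin{proof}
For $\gamma\in\GC$ we have $\hat\gamma F=R_\gamma F+(R_\gamma z_0)F$. For
$\phi\in\cR$, the operator $\hat\phi$ attaches $\phi$ to some components of $F$
and to some copies of $z_0$. Each copy that is used acquires valence at least
$3$. In both cases a set of components of $F$ is replaced by one connected
graph, and the other components are untouched. This is the form of a
coderivation. The two formulas follow from (\ref{eq:brackets}) and Lemma
\ref{lem:conj}.

Finally, suppose the inner part of $\phi\in\cR$ is a tree. Then some inner
vertex has two edges to the root, and $\phi=0$. So every non-zero graph in $\bb$
has a cycle that avoids the root.
\end{proof}

\subsection{Cohomology of $\bb$}
\begin{prop}
\label{prop:b}
Let $k\ge3$. Then $H^i(\bb)(k)=0$ for $i<0$, and the projection induces an
isomorphism $H^0(\bb)(k)\cong H^0(\GC)(k)\cong\grt(k)$.
\end{prop}

\begin{proof}
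By Theorem \ref{thm:Wi} it is enough to show that $H^i(\cR)(k)=0$ for $i\le1$.
The graphs with isolated root form a subcomplex $\cR_0$. It is $\GC$ with
degrees raised by two, so it has no cohomology in degrees $\le1$. We show that
$\cR/\cR_0$ is acyclic in weights $k\ge3$. Filtering by the number of tadpoles,
we may omit the terms with coefficient $\pm g$.

Let $\mathcal{U}$ be spanned by all connected rooted graphs with at least one
edge whose inner valences are at least $3$. Here tadpoles at the root are
allowed. Its differential $[m-\lambda,\ ]$ splits an inner vertex, or splits off
from the root a new inner vertex of valence at least $3$. The graphs with
univalent root form a subcomplex. Moving all half-edges of the root to the new
vertex maps the quotient isomorphically onto this subcomplex. So $\mathcal{U}$
is the cone of an isomorphism, and is acyclic.

Cutting at the root gives
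$\mathcal{U}=\bigoplus_{p\ge1}{\rm Sym}^p(\mathcal{J})$. Here the subcomplex
$\mathcal{J}$ is spanned by $\cR/\cR_0$ and by the tadpole at the root, which
has weight two. The differential does not increase $p$, and all weights in
$\mathcal{J}$ are positive. In the lowest weight where $\mathcal{J}$ had
cohomology, the pieces with $p\ge2$ would be acyclic, so $\mathcal{U}$ would
have cohomology too. Hence $\mathcal{J}$ is acyclic.
\end{proof}

\section{A complex for derivations}

\subsection{The algebra $A$}
For $s\ge3$, let $\kappa_s$ be the generic graded symmetric tensor in
$W^{\otimes s}$, with coefficients of degree $s-2$. Each $\kappa_s$ is then an
even element, and contracting these tensors produces no signs. Let
$A=\bigoplus_{j\ge0}A_j$ be the graded commutative algebra generated by their
coefficients, subject to
\begin{equation}
\label{eq:A}
\kappa_s\circ\kappa_{s'}=-\kappa_{s+s'-2},\qquad{\rm tr}\,\kappa_s=0\qquad(s,s'\ge3).
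\end{equation}
Here $\circ$ contracts one slot of each factor, and ${\rm tr}$ contracts two
slots of the same factor. The first relation also holds when $s$ or $s'$ is $2$.
Note that $A_1=U^*$.

\begin{lem}[cf.\ \cite{KRW1}]
\label{lem:partitions}
Suppose $3j+n\le2g$. Then $(A_j\otimes W^{\otimes n})^{\Sp}$ has a basis
consisting of the products $\prod_B\kappa_{|B|}$. They are indexed by the
partitions of the $n$ slots into blocks $B$ with $|B|\ge2$ and
$\sum_B(|B|-2)=j$.
\end{lem}

\begin{proof}
A monomial of degree $j$ in the $\kappa_s$ has at most $3j$ slots. Apply the two
fundamental theorems of invariant theory before imposing (\ref{eq:A}). They give
a basis of diagrams with $n$ free ends and with vertices $\kappa_s$, in which
two free ends may also be joined by $\kappa_2$.

The relations allow us to contract an edge at the cost of a sign, and they kill
tadpoles. So a diagram with a cycle is zero, and a forest equals
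$(-1)^{\#\text{edges}}$ times the product for its partition into components.
Conversely, this rule defines a linear map to the span of the partitions that
annihilates all relations.
\end{proof}

Let $\mu_s$ be $1/s!$ times a single vertex with $s$ hairs labelled by
$\kappa_s$, and let $\mu=\sum_{s\ge3}\mu_s$. The relations (\ref{eq:A}) say that
$d\mu+\frac12\{\mu,\mu\}=0$, or equivalently $d(e^\mu)=0$. Therefore
$$DX:=e^{-\mu}d(e^\mu X)=dX+\{\mu,X\}$$
is a differential on
$$\cC(k):=\prod_{j\ge0}A_j\otimes\GG(k+j).$$
Let $\bar\cC(k)$ be the quotient complex consisting of the terms with $j\le2$.

The element $\mu_3$ is the identity of $U$, seen in $U^*\otimes U$. The equation
for $\mu$ gives
\begin{equation}
\label{eq:mu3}
[\mu_3,\mu_3]=0\quad\text{in }A_2\otimes\hh(2).
\end{equation}
Define
$$Z(k):=\{f\in\Hom(U,\mm(k+1));\ [\mu_3,f(\mu_3)]=0\text{ in }A_2\otimes\mm(k+2)\}.$$
By (\ref{eq:mu3}), any derivation of weight $k$ of $\hh$ or of $\mm$ that maps
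$U$ into $\mm$ restricts to an element of $Z(k)$.

\begin{lem}
\label{lem:H1}
Let $k\ge2$.
\begin{enumerate}
\item[{\rm (1)}] If $g\ge3k+6$, then $H^1(\bar\cC(k))\cong Z(k)/\ad\mm(k)$. A
cocycle without a term in $A_0$ corresponds to the class of its term in $A_1$.
\item[{\rm (2)}] The zeroth cohomology of the quotient of $\bar\cC(k)$ spanned
by trees is the centralizer of $U$ in $\hh(k)$.
\end{enumerate}
\end{lem}

\begin{proof}
Filter by $j$. In case (1), Theorem \ref{thm:FNW} shows that the first page is
the single row
$$\mm(k)\to A_1\otimes\mm(k+1)\to A_2\otimes\mm(k+2),$$
with differential $[\mu_3,\ ]$. In case (2) it is the same row with $\hh$ in
place of $\mm$.
\end{proof}

\subsection{Block graphs}
Let $S$ be a finite set, whose elements we call legs.

\begin{dfn}
A block graph is a connected graph with valences at least $3$, together with a
partition of the union of its hairs and $S$ into blocks of size at least two.
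\end{dfn}

The hairs of a block graph carry no labels and produce no signs. Put
$j=\sum_B(|B|-2)$, and let $s_B$ be the number of legs in the block $B$. By
Lemma \ref{lem:partitions}, a block graph stands for an invariant element of
$A_j\otimes\GG(k+j)\otimes W^{\otimes S}$. Its weight $k$ and its degree in
$\cC(k)$ are
\begin{equation}
\label{eq:weight}
k=2\ell-2+\sum_B(2-s_B),\qquad\deg=1+2V-E-\sum_B(2-s_B).
\end{equation}
Let $\cD_S(k)$ be the space of series of block graphs of weight $k$, completed
by $j$. By (\ref{eq:A}), the differential takes the form $D=\delta+\tau+\Delta$,
where:
\begin{itemize}
\item $\delta$ splits a vertex.
\item $\tau$ sums over the hairs and over $n\ge2$. It replaces the hair by an
edge to a new vertex carrying $n$ hairs of the same block, with coefficient
$-1/n!$.
\item $\Delta$ joins two hairs into an edge. If they lie in different blocks,
these blocks are merged and the coefficient is $-1$. If they form a block by
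themselves, that block disappears and the coefficient is $2g$. In the remaining
case the coefficient is $0$.
\end{itemize}
We take these rules as the definition of $D$ for all $j$. Each coefficient of
$D^2$ is a polynomial in $g$ that vanishes for large $g$, by Lemma
\ref{lem:partitions}. So $D^2=0$ for every $g$.

\begin{lem}
\label{lem:compare}
Suppose $2g\ge k+10+|S|$. For $i\le1$,
$$H^i(\cD_S(k))\cong\big(H^i(\bar\cC(k))\otimes W^{\otimes S}\big)^{\Sp}.$$
The same holds for the quotients spanned by trees.
\end{lem}

\begin{proof}
A graph in $\bar\cC(k)$ has at most $k+4$ hairs. So Lemma \ref{lem:partitions}
identifies $(\bar\cC(k)\otimes W^{\otimes S})^{\Sp}$ with the quotient of
$\cD_S(k)$ by the terms with $j\ge3$.

Filter these terms by $j$ and then by loop order. Only $\delta$ remains. Theorem
\ref{thm:FNW} (1) holds for arbitrarily large $g$, so it applies to graphs with
numbered hairs. Hence the piece with a given $j$ has no cohomology in degrees
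below $j$. The terms with $j\ge3$ therefore have no cohomology in degrees
$\le2$.
\end{proof}

\subsection{The comparison map}
For $a\in\bb(k)$, put
$$\Psi(a):=e^{-\mu}\,\hat a(e^\mu).$$
Since $\hat a$ is a coderivation and $e^\mu$ is group-like, $\Psi(a)$ is a
series of connected graphs. So it lies in $\cC(k)$, where its degree is one more
than that of $a$. Lemma \ref{lem:action} and $d(e^\mu)=0$ give
$D\Psi(a)=\Psi([M,a])$.

In terms of block graphs, $\Psi$ is as follows.
\begin{itemize}
\item For $\gamma\in\GC$, attach $n\ge2$ hairs to $\gamma$ in all ways, with
coefficient $1/n!$. They form one block.
\item For $\phi\in\cR$, partition the edges at the root into groups in all ways.
Attach each group to a new vertex of its own. That vertex carries $n\ge2$ hairs,
with coefficient $1/n!$, and they form a block.
\end{itemize}
The polynomial argument used for $D^2$ shows that these rules define a chain map
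$\Psi\colon\bb(k)\to\cD_\emptyset(k)$ for every $g$.

\section{Cohomology of block graphs}
Throughout this section we filter by loop order. On the associated graded of
$\cD_S(k)$ the differential is $\delta+\tau$, and blocks are neither merged nor
removed.

\subsection{One block}
Fix $\ell,n\ge0$. Consider connected graphs of loop order $\ell$ and valences at
least $3$, with $n$ numbered {\it marked} hairs and a positive number of
indistinguishable {\it plain} hairs. Let $\cG$ be their span, completed by the
number of plain hairs. Its differential is $\delta+\tau$, where $\tau$ acts on
the plain hairs only.

For $\gamma\in\GC$, let $\gamma^+$ be the sum over $p\ge1$ of $1/p!$ times all
ways of attaching $p$ plain hairs to $\gamma$.

\begin{lem}
\label{lem:key}
\begin{enumerate}
\item[{\rm (1)}] If $n\ge1$ and $(\ell,n)\ne(0,1)$, then $\cG$ is acyclic.
\item[{\rm (2)}] If $n=0$ and $\ell\ge2$, then $\gamma\mapsto\gamma^+$ is a
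quasi-isomorphism from $\GC(2\ell)$ to $\cG$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cG^0$ be the complex of such graphs without plain hairs. We work in
$\cG^0\oplus\cG$. The differential raises $V$ by one, so $V$ may serve as the
degree.

{\it Step 1: removing trees.} Delete the plain hairs, and then repeatedly delete
univalent vertices. We call the result the skeleton. It is non-empty in the
cases considered. Each of its vertices carries a forest of rooted trees, where a
plain hair counts as a trivial tree. The forest is non-empty if the vertex is
bivalent in the skeleton.

Filter by the number of vertices of the skeleton. Each vertex then contributes
the complex of forests $\Q\oplus P$, or only $P$ if it is bivalent, where $P$ is
spanned by the non-empty forests. The differential of $P$ consists of $\tau$, of
splitting a vertex of a tree, and of grafting at least two of the trees on a new
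vertex.

Write $t$ for a plain hair. Let $c$ be the sum over $p\ge2$ of $1/p!$ times the
tree with one vertex and $p$ plain hairs. On the forest $e^t$, grafting gives
$ce^t$ and $\tau$ gives $-ce^t$. So $u:=e^t-1$ is a cocycle of $P$.

Now filter $P$ by the number of hairs, which removes $\tau$. Grafting all the
trees at once is a bijection from forests with at least two trees to non-trivial
single trees. So the associated graded has cohomology $\Q t$, and $\Q u\to P$ is
a filtered quasi-isomorphism.

Let $\mathcal{B}$ be spanned by the skeleta whose bivalent vertices carry $u$
and whose other vertices carry $1$ or $e^t$. It is a subcomplex, because
splitting a vertex that carries $e^t$ puts $e^t$ on both new vertices. On a
bivalent vertex the constant term is dropped, which leaves $u$. We have shown
that $\mathcal{B}\to\cG^0\oplus\cG$ is a quasi-isomorphism.

{\it Step 2: removing bivalent vertices.} Give the colour $0$ to a vertex of
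valence at least $3$ that carries $1$, and the colour $1$ if it carries $e^t$.
Give the colour $0$ to the free end of each marked hair. Filter $\mathcal{B}$ by
the number of vertices of valence at least $3$.

The associated graded is a sum of coinvariants of tensor products. There is one
factor for each maximal chain of bivalent vertices, possibly empty, that joins
two coloured points. Let $\epsilon,\epsilon'$ be their colours, and let $p_i$ be
the chain with $i\ge0$ bivalent vertices. Splitting at the first end, at the $i$
bivalent vertices, and at the last end gives, up to an overall sign,
$$p_i\longmapsto\Big(\epsilon+\sum_{h=1}^i(-1)^h+(-1)^{i+1}\epsilon'\Big)p_{i+1}.$$
The coefficient is $\epsilon-\epsilon'$ for even $i$, and $\epsilon+\epsilon'-1$
for odd $i$. So the factor is acyclic if $\epsilon\ne\epsilon'$. If
$\epsilon=\epsilon'$, its cohomology is spanned by the cocycle $p_0$.

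Since the graph is connected, $\mathcal{B}$ is quasi-isomorphic to its
subcomplex of graphs that have a single colour and no bivalent vertex. If
$n\ge1$, that colour is $0$, and the subcomplex is $\cG^0$. This includes the
case $(\ell,n)=(0,2)$, where only the $p_i$ with $i\ge1$ occur and $\cG^0=0$. If
$n=0$, the subcomplex is spanned by the elements $\gamma$ and $\gamma+\gamma^+$.
Both assertions follow.
\end{proof}

We shall apply part (1) when other blocks are present. To do so, we filter by
the total number of hairs in the other blocks. This removes the action of $\tau$
on them, so that they can be treated as marked hairs.

\subsection{The invariant part}
\begin{thm}
\label{thm:psi}
For $k\ge3$, the map $\Psi\colon\bb(k)\to\cD_\emptyset(k)$ is a
quasi-isomorphism of degree one. The quotient of $\cD_\emptyset(k)$ spanned by
trees is acyclic.
\end{thm}

\begin{proof}
Both sides vanish for odd $k$, so let $k$ be even. Filter $\bb(k)$ by loop
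order, disregarding the root and its edges. Then $\Psi$ is a filtered map. Fix
$\ell$, and define $r$ by $\ell+r=k/2+1$. Note that $\ell+r\ge3$.

By (\ref{eq:weight}), the graded piece of $\cD_\emptyset(k)$ consists of graphs
with $r$ blocks. The graded piece of $\bb(k)$ consists of rooted graphs with $r$
edges at the root, together with $\GC(k)$ when $r=1$. On rooted graphs the
graded map attaches each of these $r$ edges to a vertex of its own.

If $r=0$, the graded map is the identity.

Suppose $r\ge2$. We number the blocks and the edges at the root, and take
coinvariants of the symmetric group at the end. For $0\le i\le r$, let $\cG_i$
be the complex of graphs in which blocks $1,\dots,i$ have at least two hairs and
are acted on by $\tau$, while each remaining block is a single marked hair. For
$i\ge1$, let $\cG_i'$ be defined like $\cG_i$, except that block $i$ may also
have just one hair. There is an exact sequence
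$$0\to\cG_i\to\cG_i'\to\cG_{i-1}\to0.$$
The other blocks contain at least $r-1\ge1$ hairs, and at least two if $\ell=0$.
So $\cG_i'$ is acyclic by Lemma \ref{lem:key} (1). The connecting map
$\cG_{i-1}\to\cG_i$ is therefore a quasi-isomorphism. It is $\tau$ applied to
the hair of block $i$. Up to sign, the composite $\cG_0\to\cG_r$ is the graded
map of $\Psi$.

Suppose $r=1$, so that $\ell\ge2$. Let $\cG$ be as in Lemma \ref{lem:key} (2),
and write $\cG=\cG_{=1}\oplus\cG_{\ge2}$ according to the number of hairs. The
graded piece of $\cD_\emptyset(k)$ is $\cG_{\ge2}$, and that of $\bb(k)$ is
$\GC(k)\oplus\cG_{=1}$. The term $\gamma_1$ in the differential of $\bb$ is the
component of $\gamma^+$ in $\cG_{=1}$. The map $\Psi$ sends $\gamma$ to the
component of $\gamma^+$ in $\cG_{\ge2}$, and it is $-\tau$ on $\cG_{=1}$. So the
cone of the graded map is isomorphic to the cone of $\gamma\mapsto\gamma^+$,
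which is acyclic.

The last assertion is the case $\ell=0$. There the graded piece of $\bb(k)$
vanishes, as we saw in the proof of Lemma \ref{lem:action}.
\end{proof}

\subsection{Graphs with legs}
\begin{prop}
\label{prop:legs}
Let $k\ge3$, and let $S$ be any finite set. Then $H^1(\cD_S(k))$ is spanned by
the products of classes in $H^1(\cD_\emptyset(k))$ with partitions of $S$ into
pairs. The quotient of $\cD_S(k)$ spanned by trees is acyclic.
\end{prop}

\begin{proof}
Call a block mixed if it contains both a hair and a leg. The graphs without
mixed blocks form a subcomplex $\cD'$. It is a direct sum over the partitions of
$S$ into blocks of size at least two. A partition with $\sum_B(|B|-2)=j$
contributes $\cD_\emptyset(k+j)$, with degrees raised by $j$.

By Theorem \ref{thm:psi} and Proposition \ref{prop:b}, the complex
$\cD_\emptyset(k+j)$ has no cohomology in degrees $\le0$. So only the partitions
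into pairs contribute to $H^1(\cD')$. The tree quotient of $\cD'$ is acyclic by
Theorem \ref{thm:psi}.

It remains to treat $\cD_S(k)/\cD'$, where each graph has a mixed block. On the
associated graded for the loop order, we may fix the distribution of the legs
and the set of blocks that contain hairs. Let $r$ be the number of these blocks.
A block without hairs has $s_B\ge2$. So (\ref{eq:weight}) gives
$k\le2\ell-2+2r$, and hence $\ell+r\ge3$. In a mixed block the number of hairs
may be any positive integer.

If $r\ge2$, apply Lemma \ref{lem:key} (1) to a mixed block. The piece is
acyclic. This covers the case $\ell=0$, where $r\ge3$.

If $r=1$, then $\ell\ge2$, and the piece is quasi-isomorphic to a shift of
$\GC(2\ell)$ by Lemma \ref{lem:key} (2). By (\ref{eq:weight}) the degrees are
raised by $3+\sum_B(s_B-2)\ge2$. By Theorem \ref{thm:Wi} the piece has no
cohomology in degrees $\le1$.

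Thus $H^1(\cD_S(k)/\cD')=0$, and its tree quotient is acyclic.
\end{proof}

\section{Proof of the main results}

\subsection{The centralizer and the first cohomology}
\begin{prop}
\label{prop:main}
Let $k\ge3$.
\begin{enumerate}
\item[{\rm (1)}] If $g\ge k+6$, no non-zero element of $\hh(k)$ commutes with
$U$.
\item[{\rm (2)}] If $g\ge3k+6$, then $\Sp$ acts trivially on $Z(k)/\ad\mm(k)$,
and $\Psi$ induces an isomorphism $H^0(\bb)(k)\cong Z(k)/\ad\mm(k)$.
\end{enumerate}
\end{prop}

\begin{proof}
The centralizer of $U$ in $\hh(k)$ is a submodule of $H^{\otimes(k+2)}$. Take
$|S|=k+2$. By Lemmas \ref{lem:H1} and \ref{lem:compare} and Proposition
\ref{prop:legs}, its tensor product with $W^{\otimes S}$ has no invariants.
Since $H$ is self-dual, the centralizer is zero.

For (2), put $Y=Z(k)/\ad\mm(k)=H^1(\bar\cC(k))$. It is a subquotient of
$U^*\otimes\hh(k+1)$, hence of $H^{\otimes(k+6)}$. Take $|S|=k+6$. Lemma
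\ref{lem:compare} and Proposition \ref{prop:legs} give
$$(Y\otimes W^{\otimes S})^{\Sp}=Y^{\Sp}\otimes(W^{\otimes S})^{\Sp}.$$
So $Y$ has no non-trivial constituent. Now apply Lemma \ref{lem:compare} with
$S=\emptyset$, and Theorem \ref{thm:psi}.
\end{proof}

\subsection{From graph cocycles to symplectic derivations}
Let $k\ge3$ and $g\ge3k+6$. Put
$$\nn'(k):=\{x\in\hh(k);\ [x,U]\subset\mm(k+1)\}.$$
Let $a\in\bb(k)$ be a cocycle of degree $0$. Then $\hat a$ commutes with $d$, so
$\hat a(1)$ is a cocycle of degree one in $\GG(k)$. By Theorem \ref{thm:FNW} (2)
we can choose $y\in\GG(k)$ of degree $0$ with $dy=-\hat a(1)$. Its tree part
defines an element
$$x_a\in\hh(k).$$

Multiplication by $y$ is a coderivation of $\cF$, which we also denote by $y$.
Put $\tilde a:=\hat a+[d,y]$. This coderivation commutes with $d$ and kills $1$.
So it preserves the primitives $\GG$ and acts on $H^0(\GG)$. For $X\in\GG$, the
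element $\tilde aX$ is the sum of $\{y,X\}$ and the connected part of $\hat aX$.
The latter contains no trees, by Lemma \ref{lem:action}. Hence
\begin{equation}
\label{eq:tree}
\text{on tree parts, the action of $\tilde a$ on $H^0(\GG)$ is $\ad x_a$.}
\end{equation}
In particular $x_a\in\nn'(k)$.

\begin{prop}
\label{prop:iso}
The map $a\mapsto x_a$ and the restriction $x\mapsto(\ad x)|_U$ induce
isomorphisms
$$H^0(\bb)(k)\overset{\cong}{\longrightarrow}\nn'(k)/\mm(k)
\overset{\cong}{\longrightarrow}Z(k)/\ad\mm(k).$$
If $a,a'$ are cocycles of weights $k,k'\ge3$ and $g\ge3(k+k')+6$, then
$[x_a,x_{a'}]\equiv x_{[a,a']}$ modulo $\mm$.
\end{prop}

\begin{proof}
The second map is injective by Proposition \ref{prop:main} (1). Next,
$$\Psi(a)+Dy=e^{-\mu}\,\tilde a(e^\mu).$$
The right hand side has no term in $A_0$, and its term in $A_1$ is
$\tilde a(\mu_3)$. By (\ref{eq:tree}) and Lemma \ref{lem:H1}, the class of
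$\Psi(a)$ is that of $(\ad x_a)|_U$. So the class of $x_a$ modulo $\mm(k)$
depends only on the cohomology class of $a$, and the composite of the two maps
is the isomorphism of Proposition \ref{prop:main} (2). Therefore both maps are
bijective.

Let $y'$ be the element chosen for $a'$. Since $\hat a$ and $\hat a'$ commute
with $d$, we have
$$[\tilde a,\tilde a']=\widehat{[a,a']}+[d,b]$$
for a coderivation $b$ of degree $-1$. Write $b=y''+b'$, where $y''=b(1)\in\GG$
and $b'(1)=0$. The left hand side kills $1$, so $y''$ is an admissible choice
for $[a,a']$. The operator $b'$ preserves $\GG$, so $[d,b']$ acts as zero on
$H^0(\GG)$.

By (\ref{eq:tree}), the elements $[x_a,x_{a'}]$ and $x_{[a,a']}$ now have the
same bracket with $U$. They are equal by Proposition \ref{prop:main} (1).
\end{proof}

\subsection{The normalizer and the outer derivations}
\begin{thm}
\label{thm:normalizer}
For $k\ge1$ and $g\ge3k+9$ there is an isomorphism $\grt(k)\cong\nn(k)/\mm(k)$.
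These isomorphisms preserve the Lie bracket as long as the total weight stays in
this range. The group $\Sp$ acts trivially on $\nn(k)/\mm(k)$.
\end{thm}

\begin{proof}
For $k\le2$ both sides vanish, by Theorem \ref{thm:FNW} (3) and because $\grt_1$
starts in weight three. Let $k\ge3$. By Propositions \ref{prop:b},
\ref{prop:main} and \ref{prop:iso}, the theorem holds with $\nn'(k)$ in place of
$\nn(k)$. In particular $\nn'=\mm$ in the odd one of the weights $k$ and $k+1$.
It remains to show that $\nn'(k)\subset\nn(k)$, and we may assume that $k$ is
even.

Let $x\in\nn'(k)$, $h\in\mm(1)$ and $u\in U$. Then
$$[[x,h],u]=[x,[h,u]]-[h,[x,u]].$$
Both terms on the right lie in $\mm$, the first because
$[h,u]\in\mm(2)=[U,U]$. So $[x,h]\in\nn'(k+1)=\mm(k+1)$. Since $\mm(1)$
generates $\mm$, the element $x$ normalizes $\mm$.
\end{proof}

\begin{thm}
\label{thm:derivations}
Let $k\ge3$ and $g\ge3k+9$. Every element of $\nn(k)$ induces a derivation of
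$\ft$ and of $\mm$. Every derivation of weight $k$ of either Lie algebra arises
from a unique element of $\nn(k)$. In both cases the space of outer derivations
of weight $k$ is isomorphic to $\grt(k)$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:Hain} we may identify $\ft$ with $\mm$ in the weights $1$,
$k$, $k+1$ and $k+2$. For $x\in\nn(k)$, the map
$\ad x\colon\ft(1)\to\ft(k+1)$ respects the quadratic relations of $\ft$,
because this can be checked in $\mm(k+2)$. So it extends to a derivation of
$\ft$.

Conversely, let $f$ be a derivation of $\ft$ of weight $k$. Let $z$ span the
kernel of $\ft(2)\to\mm(2)$. Since $z$ is central, $f(z)$ commutes with $U$. So
$f(z)=0$ by Proposition \ref{prop:main} (1). It then follows from (\ref{eq:mu3})
that $f|_U\in Z(k)$. By Proposition \ref{prop:iso} there is
$x\in\nn'(k)=\nn(k)$ with $f=\ad x$ on $U$, and it is unique by Proposition
\ref{prop:main} (1).

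The derivation $f'=f-\ad x$ vanishes on $U$ and on $z$, hence on $\ft(2)$. For
$h\in\ft(1)$ and $u\in U$ we get $[f'(h),u]=f'([h,u])=0$. So $f'(h)=0$, again by
Proposition \ref{prop:main} (1), and $f'=0$.

The same proof, without $z$, applies to $\mm$. The inner derivations correspond
to $\mm(k)$, so the last assertion follows from Theorem \ref{thm:normalizer}.
\end{proof}

\subsection{The Galois obstructions}
Let $\mathfrak{k}$ be the free Lie algebra on $\sigma_3,\sigma_5,\sigma_7,\dots$,
where $\sigma_i$ has weight $2i$ in our convention. We quote two facts. First,
the arithmetic Johnson image $\hat\mm$, taken as a graded subalgebra of $\hh$
for the weight filtration, contains $\mm$ as an ideal with
$\hat\mm/\mm\cong\mathfrak{k}$ (\cite{Ha20}, \S1.5). Second, $\mathfrak{k}$
embeds in $\grt_1$ \cite{Br}. So the Deligne--Drinfeld conjecture in weight
$k/2$ is the equality $\dim\mathfrak{k}(k)=\dim\grt(k)$.

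\begin{cor}
\label{cor:galois}
Let $k\ge1$ and $g\ge3k+9$. Then $\hat\mm(k)\subset\nn(k)$, and
$$\dim\nn(k)/\hat\mm(k)=\dim\grt(k)-\dim\mathfrak{k}(k).$$
In particular $\nn(k)=\hat\mm(k)=\mm(k)$ for odd $k$. For even $k$, we have
$\nn(k)=\hat\mm(k)$ if and only if the Deligne--Drinfeld conjecture holds in
weight $k/2$.
\end{cor}

\begin{proof}
The inclusion holds because $\mm$ is an ideal of $\hat\mm$. The formula then
follows from Theorem \ref{thm:normalizer}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Br} F. Brown, Mixed Tate motives over $\mathbb{Z}$, Ann. of Math. 175
(2012).
\bibitem{CW} R. Campos and T. Willwacher, A model for configuration spaces of
points, Algebr. Geom. Topol. 23 (2023).
\bibitem{Dr} V. Drinfeld, On quasitriangular quasi-Hopf algebras and a group
closely connected with ${\rm Gal}(\overline{\Q}/\Q)$, Leningrad Math. J. 2
(1991).
\bibitem{ES} N. Enomoto and T. Satoh, New series in the Johnson cokernels of the
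mapping class groups of surfaces, Algebr. Geom. Topol. 14 (2014).
\bibitem{FNW} M. Felder, F. Naef and T. Willwacher, Stable cohomology of graph
complexes, Selecta Math. 29 (2023).
\bibitem{Ha97} R. Hain, Infinitesimal presentations of the Torelli groups, J.
Amer. Math. Soc. 10 (1997).
\bibitem{Ha20} R. Hain, Johnson homomorphisms, EMS Surv. Math. Sci. 7 (2020),
arXiv:1909.03914.
\bibitem{Ih} Y. Ihara, On the stable derivation algebra associated with some
braid groups, Israel J. Math. 80 (1992).
\bibitem{KK} N. Kawazumi and Y. Kuno, The logarithms of Dehn twists, Quantum
Topol. 5 (2014), 347--423.
\bibitem{KM} N. Kawazumi and S. Morita, The primary approximation to the
cohomology of the moduli space of curves and cocycles for the stable
characteristic classes, Math. Res. Lett. 3 (1996).
\bibitem{KRW1} A. Kupers and O. Randal-Williams, On the cohomology of Torelli
groups, Forum Math. Pi 8 (2020).
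\bibitem{KRW2} A. Kupers and O. Randal-Williams, On the Torelli Lie algebra,
Forum Math. Pi 11 (2023).
\bibitem{Mo93} S. Morita, Abelian quotients of subgroups of the mapping class
group of surfaces, Duke Math. J. 70 (1993).
\bibitem{Mo99} S. Morita, Structure of the mapping class groups of surfaces: a
survey and a prospect, Geom. Topol. Monogr. 2 (1999).
\bibitem{MSS15} S. Morita, T. Sakasai and M. Suzuki, Structure of symplectic
invariant Lie subalgebras of symplectic derivation Lie algebras, Adv. Math. 282
(2015), 291--334.
\bibitem{MSS26} S. Morita, T. Sakasai and M. Suzuki, The first Galois
obstruction in the Johnson cokernel, arXiv:2608.17673.
\bibitem{NW} F. Naef and T. Willwacher, The Johnson homomorphism, embedding
calculus and graph complexes, arXiv:2602.09915.
\bibitem{SW} P. \v{S}evera and T. Willwacher, Equivalence of formalities of the
little discs operad, Duke Math. J. 160 (2011).
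\bibitem{Ta} N. Takao, Braid monodromies on proper curves and pro-$\ell$ Galois
representations, J. Inst. Math. Jussieu 11 (2012).
\bibitem{TW} V. Turchin and T. Willwacher, Relative (non-)formality of the
little cubes operads and the algebraic Cerf lemma, Amer. J. Math. 140 (2018).
\bibitem{Wi} T. Willwacher, M. Kontsevich's graph complex and the
Grothendieck--Teichm\"uller Lie algebra, Invent. Math. 200 (2015).
\end{thebibliography}

\end{document}
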